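\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Gal}{Gal}

\title{The regular polygons whose outer billiard is self-similar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The outer billiard outside the regular $N$-gon has only periodic orbits for $N=3,4,6$, and it is completely described by self-similarity for $N=5,8,10,12$. We prove that this list is complete: for every other $N$, no finite family of self-similarities describes the dynamics. If the polygon cannot be constructed with ruler and compass, then no countable family describes it either.
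\end{abstract}

\tableofcontents

\section{Introduction}
The outer billiard map of a convex polygon $P$ reflects an exterior point in the vertex of $P$ which it sees furthest to the right. It was introduced by Neumann and made popular by Moser as a model for stability questions, see the survey \cite{Sch22}. When $P$ is a regular $N$-gon all orbits are bounded \cite{VS,Kol,GS}, and the problem is to describe them.

Apart from the lattice cases $N=3,4,6$, this has been done for four polygons, always by the same method. One finds a region on which the first return map is a scaled copy of the first return map on a larger region, and one checks that the points which never visit the small region are periodic. Tabachnikov \cite{Tab} did this for the pentagon. Bedaride and Cassaigne \cite{BC} turned the self-similarity into substitutions, and obtained the language and the complexity for the pentagon and the decagon. The octagon and the dodecagon were treated by Schwartz \cite{Sch10} and Rukhovich \cite{Ruk22}.

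These four values of $N$ are those for which $\cos(2\pi/N)$ is a quadratic irrational, and they are regarded as the only tame ones \cite{Ruk22}. The evidence for this has been experimental, see \cite{Hug,Jeo}. The difficulty is that self-similarities do exist over fields of higher degree. They were found for piecewise rotations of angle $\pi/7$ in \cite{GP,LKV}, and a computer assisted study of the heptagon and the nonagon is announced in \cite{BKRT}. One must therefore show that the self-similarities, wherever they are and however small, always leave something undescribed.

We prove this for every $N\notin\{3,4,5,6,8,10,12\}$, by hand and in a uniform way. The result is an analogue of Lagrange's theorem on periodic continued fractions: the outer billiard outside the regular $N$-gon is described by finitely many self-similarities if and only if $\cos(2\pi/N)$ has degree at most two. We also show that for the other $N$ any finite renormalization scheme has to produce infinitely many invariant components. When $\phi(N)$ is not a power of two, where $\phi$ is Euler's function, countably many self-similarities are still not enough.

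Our tool is a form of the dynamic Hadwiger invariant of Belyi, Kanel-Belov, Rukhovich and Timorin \cite{BKRT}, which we call the flux. They used its nonvanishing to prove that aperiodic orbits exist. We show that the flux of every invariant polygon lies in a fixed lattice, that the flux of a self-similar component is fixed by a dilation, and that these two facts are incompatible with the value of the total flux modulo a ramified prime.

\section{Overview of the paper}
Sections \ref{sec:outer} and \ref{sec:defs} contain the definitions. In Section \ref{sec:simpl} we replace the outer billiard near $P$ by a piecewise rotation with two pieces. The known results are recalled in Section \ref{sec:back}, and ours are stated in Section \ref{sec:results}.

The flux is defined in Section \ref{sec:flux} and computed in Section \ref{sec:comp}. In Section \ref{sec:ind} we find what self-similarity imposes on it. Section \ref{sec:arith} contains the number theory, and Section \ref{sec:proofs} completes the proofs. Section \ref{sec:filter} gives the same obstruction for the digital filter map.

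\section{Outer billiard}\label{sec:outer}
We identify the plane with $\C$. Throughout the paper $N\geq5$, and
$$a=\frac{\pi}{N},\qquad M=\operatorname{lcm}(2,N),\qquad \zeta=\exp(2\pi i/M).$$
Let $K=\Q(\zeta)\cap\R$. This field has degree $\phi(N)/2$, and its ring of integers is $\OO=\Z[\zeta]\cap\R=\Z[\zeta+\zeta^{-1}]$. We have $\phi(N)\leq4$ exactly for $N=5,6,8,10,12$.

Put $u_j=(\sin ja,\cos ja)$. Let $P$ be the regular polygon with vertices $u_j$, $j$ odd. Its sides have length $e=2\sin a$ and lie on the lines
$$\ell_j=\{z:\langle z,u_{2j}\rangle=\cos a\}.$$
Let $R$ be the rotation of angle $2a$ about the origin, so that $Ru_j=u_{j-2}$. Let $v=u_1$ and
$$V=\{z:\langle z,u_0\rangle<\cos a<\langle z,u_2\rangle\}.$$
This is a cone with vertex $v$, bounded by $\ell_0$ and $\ell_1$. The cones $R^jV$ tile the exterior of $P$.

\begin{definition}
The outer billiard map $T$ is the half-turn about $R^jv$ on the cone $R^jV$.
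\end{definition}

\section{Piecewise rotations}\label{sec:defs}
\subsection{Definitions}
A \emph{polygon} is a finite union of compact convex polygons. Sets and maps are considered up to finite unions of segments and lines. Thus unions, intersections and differences of polygons are polygons, and ``disjoint'' means ``with disjoint interiors''.

A \emph{piecewise rotation} is a bijection $f$ of a polygon, or of an unbounded polygonal region, with a finite partition into convex polygonal \emph{pieces} on each of which $f$ has the form $z\mapsto\zeta^kz+t$. An invariant polygon is \emph{periodic} if some power of $f$ is the identity on it.

If the return time to a polygon $\Delta$ is bounded, then the first return map $f_\Delta$ is a piecewise rotation and $\Omega(\Delta)=\bigcup_nf^n\Delta$ is an invariant polygon. We use these notations only in this case. The map $Z\mapsto Z\cap\Delta$ is a bijection from the $f$-invariant polygons in $\Omega(\Delta)$ to the $f_\Delta$-invariant polygons, and $Z$ is periodic if and only if $Z\cap\Delta$ is.

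\subsection{Self-similarity}
\begin{definition}
A \emph{self-similarity} of $f$ is a pair $(\Delta,h)$, where $\Delta$ is a polygon and $h$ is a similarity of ratio less than $1$, such that $h\Delta\subset\Delta$ and
$$f_{h\Delta}=h\circ f_\Delta^{\pm1}\circ h^{-1}.$$
By induction $f_{h^k\Delta}=h^k\circ f_\Delta^{(\pm1)^k}\circ h^{-k}$. The invariant polygons $\Omega_k=\Omega(h^k\Delta)$ decrease with $k$. We call them the \emph{levels} of the self-similarity.
\end{definition}

We allow $h$ to reverse the orientation. No arithmetic assumption is made on $h$ or on $\Delta$.

\begin{definition}\label{def:describe}
Let $(\Delta_i,h_i)_{i\in I}$ be a family of self-similarities, with levels $\Omega_{i,k}$. It \emph{describes} an invariant polygon $Z$ if, for every choice of integers $k_i\geq0$, there is a finite set $I'\subset I$ such that $Z\setminus\bigcup_{i\in I'}\Omega_{i,k_i}$ is periodic.
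\end{definition}

The basic example is a single self-similarity for which $Z\setminus\Omega_0$ and $\Omega_0\setminus\Omega_1$ are periodic. The itineraries of the pieces of $h\Delta$ then define a substitution, and the language is obtained by iterating it, as in \cite{Tab,BC}. In Definition \ref{def:describe} the levels of different self-similarities may overlap, and need not lie in $Z$. A family which describes $Z$ also describes every invariant polygon contained in $Z$.

The next notion is modelled on the recursive tilings of \cite{LKV}. It allows a region to split into several smaller copies at every scale.

\begin{definition}
The map $f$ is \emph{renormalizable} on an invariant polygon $Z$ if there are finitely many piecewise rotations $f_1,\dots,f_s$ with the following property. For every $\varepsilon>0$, $Z$ is the disjoint union of a periodic polygon and of finitely many polygons $\Omega(\Delta)$, where each $f_\Delta$ is conjugate to some $f_i$ by a similarity of ratio less than $\varepsilon$.
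\end{definition}

\section{Simplification of the problem}\label{sec:simpl}
\subsection{The first invariant region}
The map $T$ commutes with $R$. As in \cite{BC} we work with the quotient map $\hat T:V\to V$, which sends $z$ to the unique point $R^jTz$ lying in $V$. It is a piecewise rotation.

Let $m=\lceil N/2\rceil-1$, so that $\pi/2-ma=\pi/M$. The point
$$c=\frac{u_{m+1}}{\cos ma}=v+\tan (ma)\,(\cos a,-\sin a)$$
lies on the bisector of $V$, at distance $\sin a\tan ma$ from $\ell_0$ and $\ell_1$. Let $S$ be the regular $M$-gon with centre $c$ and a side on $\ell_0$. Since $M$ is an even multiple of $N$, it also has a side on $\ell_1$, and $S\subset V$. Its sides have length $2\sin a\tan (ma)\tan(\pi/M)=e$. The polygons $R^jS$ form the first necklace of \cite{VS,Kol,GS}.

\begin{definition}
The \emph{first region} is the convex hull $H=\conv(v,S)\subset V$.
\end{definition}

\subsection{A map with two pieces}
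Let $J$ be the reflection in the line through $0$ and $c$. We have $Ju_j=u_{2m+2-j}$, $JP=P$ and $JS=S$. Put
$$x=\cos a\tan ma,\qquad p=(x,\cos a),\qquad q=(x+e,\cos a),\qquad v'=u_{-1}.$$
The abscissa of $c$ is $x+e/2$, so $[p,q]$ is the side of $S$ on $\ell_0$. The point $p$ is a multiple of $u_m$, so $Jp=R^{-1}p$. This point is a vertex of $S$, and it lies on $\ell_1$ and $\ell_{m+1}$. Since $|Jp-v|=|p-v'|=|q-v|$, it is the end of the side of $S$ on $\ell_1$ which is further from $v$. Define
$$H'=\conv(P,Jp),\qquad B=H\cup H',\qquad g(z)=R^{-m}(2v-z).$$

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.5]
\draw[dashed] (22.5:1)--(-22.5:1)--(-67.5:1);
\draw[dashed] (2.230,0.924)--(1.689,0.383)--(1.689,-0.383);
\draw[thick] (112.5:1)--(157.5:1)--(202.5:1)--(247.5:1)--(2.996,-0.924)--(3.537,-0.383)--(3.537,0.383)--(2.996,0.924)--cycle;
\draw[thick] (67.5:1)--(2.230,-0.924);
\node at (0,0) {$P$}; \node at (2.613,0) {$S$};
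\node[above] at (112.5:1) {$v'$}; \node[above] at (67.5:1) {$v$};
\node[above] at (2.230,0.924) {$p$}; \node[above] at (2.996,0.924) {$q$};
\node[below] at (247.5:1) {$Jv'$}; \node[below] at (2.230,-0.924) {$Jp$};
\node[below] at (2.996,-0.924) {$Jq$};
\end{tikzpicture}
\caption{The polygon $B$ for $N=8$. The segment $[v,Jp]$ separates $H'$ from $H$.}
\end{figure}

In counterclockwise order, the boundaries of $H$ and $H'$ are
\begin{equation}\label{eq:bd}
\begin{aligned}
\partial H&:\ [v,Jp],\ [Jp,Jq],\ \text{an arc of $\partial S$ from $Jq$ to $q$},\ [q,v];\\
\partial H'&:\ [Jp,v],\ [v,v'],\ \text{an arc of $\partial P$ from $v'$ to $Jv'$},\ [Jv',Jp].
\end{aligned}
\end{equation}
The two polygons lie on opposite sides of $\ell_1$. Both arcs are invariant under $J$, and therefore $JB=B$.

\begin{lemma}\label{lem:two}
The map $G$ equal to $g$ on $H$ and to $R$ on $H'$ is a piecewise rotation of $B$, with $GH=JH$ and $GH'=JH'$. Moreover:
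\begin{enumerate}
\item $H$ is invariant under $\hat T$, we have $G_H=\hat T|_H$, and $G$ is periodic outside the orbit of $H$.
\item If $N$ is even, $G$ commutes with the half-turn $\iota(z)=c-z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $2v-c=u_{1-m}/\cos ma$, so $gc=c$. Thus $g$ is the rotation of angle $\pi-2ma=2\pi/M$ about $c$, and $gS=S$. As $gv=u_{2m+1}=Jv$, we get $gH=JH$. Also $RH'=\conv(P,p)=JH'$. Since $JB=B$, the map $G$ is a bijection of $B$.

An orbit which spends $N$ consecutive steps in $H'$ is periodic and contained in $H'$. Hence a point $z\in H$ returns to $H$ in bounded time. Its first return has the form $R^jgz=R^{j-m}Tz$ and lies in $V$, so it is $\hat Tz$. Outside the orbit of $H$ we have $G=R$.

If $N$ is even, then $c=(1/\sin a,0)$, $S=c-P$ and $Jp=c-v$. So $\iota$ exchanges $H$ and $H'$, and $\iota R\iota=g$.
\end{proof}

\section{Background}\label{sec:back}
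For $N=6$ the map $T$ permutes the tiles of a periodic tiling, and $H$ is periodic. The same happens for the triangle and the square. The other complete results can be summarized as follows.

\begin{theorem}[\cite{Tab,BC,Ruk19,Sch10,Ruk22}]\label{thm:known}
For $N=5,8,10,12$, the region $H$ is described by finitely many self-similarities of $\hat T$.
\end{theorem}

The proof for $N=12$ is computer assisted. In these four cases the dynamics on the rest of the plane is deduced from the dynamics on $H$. For general $N$ the following is known.

\begin{theorem}[\cite{BKRT}]
If $N\neq3,4,6$, the outer billiard outside the regular $N$-gon has aperiodic orbits.
\end{theorem}

We do not use this statement, but we use the idea of its proof, which is a two-dimensional version of the Sah--Arnoux--Fathi invariant. For interval exchanges it is well known that a self-similarity of ratio $\eta$ forces this invariant to vanish unless $1/\eta$ is a Galois conjugate of $\eta$; see \cite{McM,DS}. We use the same mechanism, and we borrow the name flux from \cite{McM}. On flux for polytope exchanges see also \cite{Sch26}.

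\section{Results}\label{sec:results}
\begin{theorem}\label{thm:finite}
The region $H$ is described by finitely many self-similarities of $\hat T$ if and only if $N\in\{5,6,8,10,12\}$.
\end{theorem}

\begin{theorem}\label{thm:renorm}
Let $N\notin\{5,6,8,10,12\}$. If $\hat T$ is renormalizable on $H$, then $H$ contains infinitely many pairwise disjoint invariant polygons which are not periodic.
\end{theorem}

\begin{theorem}\label{thm:count}
Suppose that the regular $N$-gon cannot be constructed with ruler and compass, that is, $\phi(N)$ is not a power of two. Then no countable family of self-similarities of $\hat T$ describes $H$.
\end{theorem}

Theorem \ref{thm:count} applies to $N=7,9,11,13,14,18,19,\dots$, a set of density one. Theorem \ref{thm:renorm} shows that the splitting into infinitely many components, which was found for the examples of \cite{LKV}, cannot be avoided for regular polygons.

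\begin{remark}
These theorems concern geometric self-similarities, which are the source of the substitutions in \cite{Tab,BC,Ruk22}. We do not prove that the language cannot be substitutive for some other reason. Nor do we decide for which $N$ the map is renormalizable.
\end{remark}

\section{The flux}\label{sec:flux}
\subsection{Definition}
Let $\Lambda^2\R$ be the exterior square of $\R$ as a vector space over $\Q$. A number $\eta>0$ acts on it by
$$\eta\cdot(s\wedge t)=\eta s\wedge\eta t.$$
For an oriented segment $E=[z,z']$ with unit direction $u$, put
$$w(E)=\langle z,u\rangle\wedge\langle z',u\rangle .$$
This changes sign when $E$ is reversed, and it is invariant under linear isometries. A segment or a line is \emph{admissible} if it is parallel to a power of $\zeta$. For a convex polygon $Q$, let $W(Q)$ be the sum of $w(E)$ over the admissible edges of $Q$, oriented counterclockwise.

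\begin{definition}
Let $Z$ be an invariant polygon of $f$, cut into convex pieces $Q$ on which $f$ is an isometry. The \emph{flux} of $Z$ is
$$\Phi(Z)=\Phi(f|_Z)=\sum_Q\big(W(fQ)-W(Q)\big)\in\Lambda^2\R.$$
\end{definition}

Call a function of oriented admissible segments \emph{additive} if it is odd under reversal and additive under subdivision. The sum of an additive function over the admissible edges of all the pieces of a partition of a polygon depends only on the polygon.

The function $w$ is not additive. However, if $\gamma(z)=\zeta^kz+t$, then
\begin{equation}\label{eq:edge}
w(\gamma E)-w(E)=\langle t,\zeta^ku\rangle\wedge|E|,
\end{equation}
and this is an additive function of $E$. Passing to a common refinement, we see that $\Phi(Z)$ does not depend on the partition. Moving the origin to a point $o$ changes $w(E)$ by the additive function $-\langle o,u\rangle\wedge|E|$. Since both the $Q$ and the $fQ$ partition $Z$, the flux does not depend on the origin either.

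\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The flux is additive on disjoint invariant polygons.
\item $\Phi(f_\Delta)=\Phi(f|_{\Omega(\Delta)})$.
\item A periodic polygon has flux zero.
\item If $h(z)=\eta\zeta^kz+t$ with $\eta>0$, then $\Phi(h\,f|_Z\,h^{-1})=\eta\cdot\Phi(f|_Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point is clear. For the second, cut $\Delta$ into convex pieces $Q$ with constant itinerary up to the return time $n_Q$. The polygons $f^jQ$, $0\leq j<n_Q$, partition $\Omega(\Delta)$, and the sum defining the flux telescopes. A similar telescoping gives $\Phi(f^n|_Z)=n\Phi(f|_Z)$, whence the third point. The last one follows from the definition, with the origin taken at $h(0)$.
\end{proof}

\subsection{Integrality}
For $b>0$, let $\Lambda^2(b\OO)$ be the subgroup of $\Lambda^2\R$ generated by the $s\wedge t$ with $s,t\in b\OO$. A group of maps $z\mapsto\zeta^kz+t$ is of \emph{type $b$} if all the translations which it contains have their vector in $b\Z[\zeta]$.

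\begin{lemma}\label{lem:int}
Suppose that all the isometries used by $f$ belong to a group $\Gamma$ of type $b$. Let $Z$ be any invariant polygon.
\begin{enumerate}
\item We have $\Phi(Z)\in\Lambda^2(b\OO)$.
\item If a half-turn $\iota\in\Gamma$ commutes with $f$ and $\iota Z=Z$, then $\Phi(Z)\in2\Lambda^2(b\OO)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $A=b\OO$. We first construct a function $\psi:\R\to\Lambda^2\R/\Lambda^2A$ such that
\begin{equation}\label{eq:psi}
\psi(-s)=\psi(s),\qquad\psi(s+t)=\psi(s)+t\wedge s\qquad(s\in\R,\ t\in A).
\end{equation}
Choose a point $s_0$ in each orbit of the group of maps $s\mapsto\pm(s+t)$, $t\in A$, and set $\psi(\pm(s_0+t))=t\wedge s_0$. This is well defined: if $s_0+t=-(s_0+t')$, then
$$(t-t')\wedge s_0=-\tfrac12(t-t')\wedge(t+t')=-t\wedge t'\in\Lambda^2A.$$
If $s=\epsilon(s_0+t')$ with $\epsilon=\pm1$, then $\psi(s+t)-\psi(s)=\epsilon t\wedge s_0$, which is $t\wedge s$ modulo $\Lambda^2A$. This proves \eqref{eq:psi}.

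Next we choose on every admissible line $\ell$ an isometric coordinate $\tau_\ell:\ell\to\R$, in such a way that every $\gamma\in\Gamma$, read in the coordinates of $\ell$ and $\gamma\ell$, has the form $s\mapsto\pm(s+t)$ with $t\in A$. To do so, take one line in each $\Gamma$-orbit. Its stabilizer consists of translations along it, whose lengths lie in $b\Z[\zeta]\cap\R=A$, and possibly of half-turns. If there are half-turns, put the zero of the coordinate at the centre of one of them. Then transport the coordinate to each other line of the orbit by some element of $\Gamma$.

Let $E=[z,z']\subset\ell$, and let $s,s'$ be the coordinates of $z,z'$. There is a constant $\kappa_\ell$ such that $w(E)=(s+\kappa_\ell)\wedge(s'+\kappa_\ell)$. Modulo $\Lambda^2A$ we can therefore write
$$w(E)=\Big(s\wedge s'-\psi(s')+\psi(s)\Big)+\Big(\kappa_\ell\wedge(s'-s)+\psi(s')-\psi(s)\Big).$$
By \eqref{eq:psi} the first bracket is $\Gamma$-invariant, so it takes the same value on an edge of $Q$ and on the corresponding edge of $fQ$. The second bracket is additive, so it has the same sum over the partition $(Q)$ as over the partition $(fQ)$. Thus $\Phi(Z)\in\Lambda^2A$.

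For the second point, put the origin at the centre of $\iota$, so that $W(\iota Q)=W(Q)$. Let $Z^+$ be the part of $Z$ on one side of a line through the origin. For $z\in Z^+$ let $\bar fz$ be the one of $fz$, $\iota fz$ which lies in $Z^+$. This is a piecewise rotation of $Z^+$ with isometries in $\Gamma$. Its pieces $Q$, together with the $\iota Q$, partition $Z$. Hence $\Phi(f|_Z)=2\Phi(\bar f)$, and the first point applies to $\bar f$.
\end{proof}

\section{Computation of the flux}\label{sec:comp}
Put $\lambda=\zeta+\zeta^{-1}$ and $b=2e/(2-\lambda)$.

\begin{proposition}\label{prop:flux}
We have
$$\Phi(\hat T|_H)=\Phi(G)=\begin{cases}b\wedge\lambda b&\text{if $N$ is odd,}\\ 2\,(b\wedge\lambda b)&\text{if $N$ is even.}\end{cases}$$
There is a group of type $b$ which contains $R$ and $g$, and also $\iota$ if $N$ is even.
\end{proposition}
\begin{proof}
The two fluxes are equal by Lemmas \ref{lem:two} and \ref{lem:basic}. The reflection $J$ is linear, preserves admissibility and reverses the orientation, so $W(JQ)=-W(Q)$. Hence
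$$\Phi(G)=-2\big(W(H)+W(H')\big).$$
All the edges in \eqref{eq:bd} are admissible. The edges $[v,Jp]$ and $[Jp,v]$ cancel. Each of the two arcs is sent by $J$ to its reverse, so it contributes zero. What remains is
\begin{align*}
W(H)+W(H')&=w([q,v])+w([v,v'])+w([v',p])+w([p,q])\\
&=(x+e)\wedge\tfrac e2+0+(-\tfrac e2)\wedge x+x\wedge(x+e)=2\,x\wedge e.
\end{align*}
Thus $\Phi(G)=4\,e\wedge x$. If $N$ is even, then $2-\lambda=e^2$, so $b=1/\sin a$ and $x=\cos a\cot a=b-e/2$. If $N$ is odd, then $\lambda=2\cos a$ and $x=\cos a\cot(a/2)=(b-e)/2$. The formula follows, since $2e\wedge b=(2-\lambda)b\wedge b=b\wedge\lambda b$.

If $N$ is even, then $c=b$, and we take the group of all maps $\zeta^kz+t$ with $t\in b\Z[\zeta]$. If $N$ is odd, we take the maps
$$z\mapsto\epsilon R^kz+t,\qquad\epsilon=\pm1,\quad t\in(1-\epsilon)v+2e\Z[\zeta].$$
As $v-Rv=e$, we have $2R^kv\in2v+2e\Z[\zeta]$ for all $k$, so these maps form a group. It contains $R$ and $g$. Since $N$ is odd, a translation in this group has $\epsilon=1$, and its vector lies in $2e\Z[\zeta]\subset b\Z[\zeta]$.
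\end{proof}

\section{Induction}\label{sec:ind}
In this section $f$ is any piecewise rotation.

\subsection{One self-similarity}
\begin{lemma}\label{lem:zoom}
Let $(\Delta,h)$ be a self-similarity with levels $\Omega_k$, and let $n$ be the number of pieces of $f_\Delta$.
\begin{enumerate}
\item There are $r\geq1$ and $0<\eta<1$ such that, for every invariant polygon $Z$ and all large $k$,
$$\Phi(Z\cap\Omega_{k+r})=\eta\cdot\Phi(Z\cap\Omega_k).$$
\item Given finitely many disjoint invariant polygons, for all large $k$ at most $2n$ of them meet $\Omega_k$ in a polygon which is not periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
Put the origin at the fixed point of $h$. Near the origin an invariant polygon $Z$ coincides with a cone $C$, that is, a finite union of sectors with vertex $0$ (possibly empty, or the whole plane). For large $k$ we have $Z\cap h^k\Delta=C\cap h^k\Delta$. The polygon
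$$\Delta_k=\Delta\cap h^{-k}C$$
is then invariant under $f_\Delta$. Moreover $Z\cap\Omega_k=\Omega(h^k\Delta_k)$, and the first return map on $h^k\Delta_k$ is conjugate by $h^k$ to the restriction of $f_\Delta^{\pm1}$ to $\Delta_k$.

Let $Q$ be a piece of $f_\Delta$, with isometry $\gamma$. Call it \emph{moving} if $\gamma(0)\neq0$, and in that case let $L_Q$ be the line through $0$ and $\gamma^{-1}(0)$. We claim:
\begin{itemize}
\item[$(*)$] a boundary ray of $h^{-k}C$ which meets the interior of a moving piece $Q$ lies on $L_Q$.
\end{itemize}
Indeed $\gamma$ maps a segment of this ray into the interior of $\Delta$. By invariance of $\Delta_k$, the image lies in the boundary of $h^{-k}C$, hence on a line through $0$. So the line of the ray contains $\gamma^{-1}(0)$.

By $(*)$, each of the at most two parts into which $L_Q$ cuts $Q$ is either contained in $\Delta_k$ or disjoint from it. So among disjoint polygons $Z$, at most $2n$ have a $\Delta_k$ which meets a moving piece. For the others, $f_\Delta$ acts on $\Delta_k$ by rotations $z\mapsto\zeta^jz$, its orbits have at most $M$ points, and $Z\cap\Omega_k$ is periodic. This proves the second point.

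Suppose that $h^r(z)=\eta z$ for some $r\geq1$ and $\eta>0$. We may take $r$ even. Then $h^rC=C$, and $h^r$ conjugates the first return maps on $C\cap h^k\Delta$ and on $C\cap h^{k+r}\Delta$. The first point follows from Lemma \ref{lem:basic}.

Otherwise $h$ preserves the orientation and its angle is an irrational multiple of $\pi$. We show that $\Phi(Z\cap\Omega_k)=0$ for large $k$, so that any $r$ and $\eta$ will do. Up to sign, this flux is the sum of the terms \eqref{eq:edge}, for the isometries $h^k\gamma h^{-k}$, over the admissible boundary segments of the polygons $C\cap h^kQ$. For large $k$ no edge of $h^kQ$ is admissible, and no boundary ray of $h^{-k}C$ lies on one of the lines $L_Q$. By $(*)$ the moving pieces then give no term. The other pieces give zero, because their isometries fix the origin.
\end{proof}

\subsection{Homogeneous polygons}
\begin{definition}
An invariant polygon $Z$ is \emph{homogeneous} if there is $0<\eta<1$ such that $\eta\cdot\Phi(Z')=\Phi(Z')$ for every invariant polygon $Z'\subset Z$.
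\end{definition}

Periodic polygons are homogeneous. So is an invariant polygon contained in a homogeneous one, and so is the union of two polygons which are homogeneous with the same $\eta$.

\begin{proposition}\label{prop:homog}
An invariant polygon $Z$ is a finite union of homogeneous polygons in each of the following cases.
\begin{enumerate}
\item $Z$ is described by finitely many self-similarities.
\item $f$ is renormalizable on $Z$, and $Z$ contains no infinite family of disjoint non-periodic invariant polygons.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Let $\Omega_{i,k}$ be the levels of the self-similarities $(\Delta_i,h_i)$, and let $n_i$ be the number of pieces of $f_{\Delta_i}$. For every $k$, a non-periodic invariant polygon in $Z$ meets some $\Omega_{i,k}$ in a non-periodic polygon. By the second point of Lemma \ref{lem:zoom}, a family of disjoint non-periodic invariant polygons in $Z$ therefore has at most $2\sum n_i$ members.

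It follows that there is $k_0$ such that $Z\cap(\Omega_{i,k}\setminus\Omega_{i,k+1})$ is periodic for all $i$ and all $k\geq k_0$. If $Z'\subset Z\cap\Omega_{i,k_0}$ is invariant, then $\Phi(Z'\cap\Omega_{i,k})=\Phi(Z')$ for all $k\geq k_0$. By the first point of Lemma \ref{lem:zoom}, $Z\cap\Omega_{i,k_0}$ is homogeneous. The rest of $Z$ is periodic.

2. Consider the Boolean algebra of invariant polygons in $Z$ modulo the periodic ones. It has no infinite family of disjoint nonzero elements, so it is finite. It is enough to show that a polygon $Z'$ which represents an atom is homogeneous. An invariant polygon in $Z'$ has flux $0$ or $\Phi(Z')$, so we only need some $\eta<1$ which fixes $\Phi(Z')$.

For each $\varepsilon$, the polygon $Z'$ is contained, up to a periodic polygon, in some $\Omega(\Delta)$ with $f_\Delta=hf_ih^{-1}$ and $h$ of ratio less than $\varepsilon$. Like $f|_Z$, such a map $f_i$ has only finitely many invariant polygons modulo the periodic ones. Hence there are one map $f_i$, one $f_i$-invariant polygon $Y$, and infinitely many similarities $h_j$ with distinct ratios $\eta_j$, such that
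$$\Phi(Z')=\Phi(h_j\,f_i|_Y\,h_j^{-1}).$$
Fix a partition of $Y$ into pieces, and list the elements $w(f_iE)-w(E)$ for all edges $E$ of all pieces, admissible or not. With the origin at $h_j(0)$, we see that $\Phi(Z')=\eta_j\cdot\omega_j$, where $\pm\omega_j$ is the sum of those elements for which $h_jE$ is admissible. There are finitely many such sums, so $\omega_j=\omega_{j'}$ for some $j,j'$ with $\eta_j<\eta_{j'}$. Then $\eta_j/\eta_{j'}$ fixes $\Phi(Z')$.
\end{proof}

\section{Arithmetic}\label{sec:arith}
For a field automorphism $\sigma$ of $\C$, define a $\Q$-linear map $\omega\mapsto\omega^\sigma$ from $\Lambda^2\R$ to $\C$ by $(s\wedge t)^\sigma=s\,\sigma(t)-t\,\sigma(s)$. It satisfies
\begin{equation}\label{eq:char}
(\eta\cdot\omega)^\sigma=\eta\,\sigma(\eta)\,\omega^\sigma.
\end{equation}
Every element of $\Gal(K/\Q)$ extends to an automorphism of $\C$.

\begin{lemma}\label{lem:ram}
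If $\phi(N)\geq6$, some prime ideal $\mathfrak p$ of $\OO$ has an inertia group of order at least $3$ in $\Gal(K/\Q)$.
\end{lemma}
\begin{proof}
Let $n=M/2$ if $M\equiv2 \pmod 4$, and $n=M$ otherwise. Then $\Gal(K/\Q)=(\Z/n)^*/\{\pm1\}$. If a prime power $l^k$ divides $n$ exactly, the inertia group above $l$ is the image of the factor $(\Z/l^k)^*$. If $n=l^k$, it has order $\phi(N)/2\geq3$. Otherwise $n/l^k\geq3$, the factor does not contain $-1$, and the inertia group has order $\phi(l^k)$. This is at least $3$ unless $l^k\in\{3,4\}$. So the conclusion could fail only for $n=12$, which is excluded.
\end{proof}

\begin{lemma}\label{lem:nosum}
Let $\phi(N)\geq6$, and let $\mu$ be such that $\OO=\Z[\mu]$. Then $1\wedge\mu$ is not a finite sum $\sum\omega_i$ with $\omega_i\in\Lambda^2\OO$, $\eta_i\cdot\omega_i=\omega_i$ and $0<\eta_i<1$.
\end{lemma}
\begin{proof}
Suppose that it is. For integer polynomials $F_1,F_2$, the polynomial $F_1(X)F_2(Y)-F_2(X)F_1(Y)$ is divisible by $Y-X$. So there are $A_i\in\Z[X,Y]$ such that, for all $\sigma$,
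$$\omega_i^\sigma=(\sigma\mu-\mu)\,A_i(\mu,\sigma\mu).$$
As $(1\wedge\mu)^\sigma=\sigma\mu-\mu$, we have $\sum_iA_i(\mu,\sigma\mu)=1$ whenever $\sigma|_K\neq1$.

Take $\mathfrak p$ as in Lemma \ref{lem:ram}, with inertia group $I$. For $\sigma\in I$ we have $\sigma\mu\equiv\mu$, hence $A_i(\mu,\sigma\mu)\equiv A_i(\mu,\mu)$, modulo $\mathfrak p$. So there is an index $i$ with $A_i(\mu,\mu)\notin\mathfrak p$. For this one index, $\omega_i^\sigma\neq0$ for \emph{every} automorphism $\sigma$ of $\C$ whose restriction to $K$ lies in $I\setminus\{1\}$. By \eqref{eq:char}, all these automorphisms send $\eta_i$ to $1/\eta_i$.

Since $|I|\geq3$, we can choose two of them, $\sigma$ and $\sigma'$, whose product is again one of them. Then $1/\eta_i=\sigma\sigma'(\eta_i)=\eta_i$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:odd}
If $\phi(N)$ is not a power of two, there is an automorphism $\sigma$ of $\C$ such that $\sigma|_K\neq1$ and $\eta\,\sigma(\eta)\neq1$ for all $0<\eta<1$.
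\end{lemma}
\begin{proof}
Let $l$ be an odd prime dividing $[K:\Q]$, and let $\mathcal T$ be a transcendence basis of $\C$ over $\Q$. The profinite group $\Gal(\C/\Q(\mathcal T))$ maps onto $\Gal(K/\Q)$. A Sylow pro-$l$ subgroup maps onto the Sylow $l$-subgroup, so it contains an element $\sigma$ with $\sigma|_K\neq1$. Every complex number has a finite $\sigma$-orbit of odd length. If $\sigma(\eta)=1/\eta$, then $\sigma^2(\eta)=\eta$, hence $\sigma(\eta)=\eta$ and $\eta^2=1$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}
\subsection{The obstruction}
\begin{proposition}\label{prop:main}
Let $f$ be a piecewise rotation, $Y$ an invariant polygon, $b>0$, and $\OO=\Z[\mu]$.
\begin{enumerate}
\item Let $\phi(N)\geq6$, and let the isometries of $f$ belong to a group $\Gamma$ of type $b$. Assume that either $\Phi(Y)=b\wedge\mu b$, or $\Phi(Y)=2(b\wedge\mu b)$ and some half-turn $\iota\in\Gamma$ commutes with $f$ and preserves $Y$. Then $Y$ is not a finite union of homogeneous polygons.
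\item If $\phi(N)$ is not a power of two and $\Phi(Y)$ is a nonzero rational multiple of $b\wedge\mu b$, then no countable family of self-similarities describes $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Suppose that $Y=Z_1\cup\dots\cup Z_s$, where $Z_i$ is homogeneous with constant $\eta_i$. In the second case $\iota Z_i$ is homogeneous with the same constant, by Lemma \ref{lem:basic}, and we replace $Z_i$ by $Z_i\cup\iota Z_i$. Removing from each $Z_i$ the previous ones, we make them disjoint.

Put $\omega_i=b^{-1}\cdot\Phi(Z_i)$ in the first case, and take half of this element in the second. By Lemma \ref{lem:int}, $\omega_i\in\Lambda^2\OO$. We have $\eta_i\cdot\omega_i=\omega_i$ and $\sum\omega_i=1\wedge\mu$. This contradicts Lemma \ref{lem:nosum}.

2. Take $\sigma$ as in Lemma \ref{lem:odd}. Then $(b\wedge\mu b)^\sigma=b\,\sigma(b)(\sigma\mu-\mu)\neq0$, so $\Phi(Y)^\sigma\neq0$.

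Let $Z$ be an invariant polygon with $\Phi(Z)^\sigma\neq0$, and let $\Omega_k$ be the levels of a self-similarity. We claim that $\Phi(Z\setminus\Omega_k)^\sigma\neq0$ for some $k$. Otherwise $\Phi(Z\cap\Omega_k)^\sigma=\Phi(Z)^\sigma$ for all $k$. Then Lemma \ref{lem:zoom} and \eqref{eq:char} give $\eta\,\sigma(\eta)=1$ for some $0<\eta<1$, which is impossible.

Given self-similarities with levels $\Omega_{i,k}$, $i=1,2,\dots$, we apply the claim repeatedly. We obtain integers $k_1,k_2,\dots$ such that every polygon
$$Y\setminus(\Omega_{1,k_1}\cup\dots\cup\Omega_{j,k_j})$$
has nonzero flux. None of them is periodic, so the family does not describe $Y$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:finite}, \ref{thm:renorm} and \ref{thm:count}}
For $N=5,6,8,10,12$, Theorem \ref{thm:finite} is contained in Section \ref{sec:back}. For all other $N$ we have $\phi(N)\geq6$. By Lemma \ref{lem:two} and Proposition \ref{prop:flux}, the first part of Proposition \ref{prop:main} applies to the map $G$, with $Y=B$ and $\mu=\lambda$.

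Suppose that $H$ were a finite union of polygons $Z_i$ homogeneous for $\hat T$. Since $\hat T|_H=G_H$, the $G$-orbit of each $Z_i$ would be homogeneous for $G$, by Lemma \ref{lem:basic}. The rest of $B$ is periodic, so $B$ would be a finite union of homogeneous polygons. This is impossible. Hence neither hypothesis of Proposition \ref{prop:homog} holds for $H$, and Theorems \ref{thm:finite} and \ref{thm:renorm} follow.

Theorem \ref{thm:count} is the second part of Proposition \ref{prop:main}, with $f=\hat T$ and $Y=H$. \qed

\begin{remark}
The negative statements also hold for the map $T$ itself, on the region $\bigcup_jR^jH$. Indeed, for a $\hat T$-invariant polygon $Z$, the flux of $T$ on $\bigcup_jR^jZ$ is $N\Phi(\hat T|_Z)$. This gives the analogue of Theorem \ref{thm:count}. Moreover, the union of the rotated copies of a polygon homogeneous for $T$ is homogeneous, and so its trace on $V$ is homogeneous for $\hat T$. This gives the two other statements.
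\end{remark}

\begin{remark}
When $K$ is quadratic, a number $\eta\in K$ multiplies $b\wedge\lambda b$ by its norm, and a reflection changes the sign of the flux. This agrees with the known case of the pentagon. The ratio of Tabachnikov's self-similarity is $\sqrt5-2$, a unit of norm $-1$, and the similarity reverses the orientation.
\end{remark}

\section{The digital filter map}\label{sec:filter}
Let $\theta=2\pi j/N\in(0,\pi)$ with $j$ prime to $N$, and let $\mu=2\cos\theta$. The digital filter map of \cite{CL} is the map of the square $[-\frac12,\frac12)^2$ given by
$$F(s,t)=(t,\ \mu t-s-n),$$
where the integer $n$ brings the second coordinate back to $[-\frac12,\frac12)$. Hughes \cite{Hug} observed that it is related to the outer billiard outside polygons with an even number of sides. For the version of this map on $[0,1)^2$, self-similar descriptions in all the quadratic cases are given in \cite{KLV,ABPS}.

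Put $\xi=\exp(i\theta)$. In the coordinate $z=\xi t-s$ the square becomes a rhombus, and $F$ becomes the piecewise rotation $z\mapsto\xi(z-n)$.

\begin{theorem}
If $\phi(N)\geq6$, the rhombus is not described by finitely many self-similarities of $F$, and if $F$ is renormalizable then it has infinitely many disjoint non-periodic invariant polygons. If $\phi(N)$ is not a power of two, the rhombus is not described by countably many self-similarities.
\end{theorem}
\begin{proof}
We have $\OO=\Z[\mu]$. The map $F$ commutes with $z\mapsto-z$, and all the isometries involved lie in the group of maps $\zeta^kz+t$, $t\in\Z[\zeta]$, which is of type $1$. By Propositions \ref{prop:homog} and \ref{prop:main}, it is enough to show that $\Phi(F)=2(1\wedge\mu)$.

The integer $n$ takes the values $0$ and $\pm1$. The piece $n=0$ contributes nothing. The piece $n=1$ is a triangle with oriented edge vectors $\xi/2$, $\bar\xi/2$ and $-\mu/2$. By \eqref{eq:edge}, an edge $E$ of direction $u$ contributes $-\operatorname{Re}(u)\wedge|E|$. So the triangle contributes
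$$2\left(-\tfrac\mu2\wedge\tfrac12\right)+1\wedge\tfrac\mu2=1\wedge\mu.$$
By symmetry the piece $n=-1$ contributes the same amount.
\end{proof}

\end{document}
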